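\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\pl}{{\boxplus}}
\newcommand{\mi}{{\boxminus}}
\newcommand{\Lip}{\mathrm{Lip}}

\newtheorem{pro}{Proposition}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\newtheorem{theo}[pro]{Theorem}
\newenvironment{rem}
{\par\medskip\refstepcounter{pro}\noindent{\bf Remark \thepro\ }}
{\par\hfill$\square$\par\smallskip}
\newenvironment{proof}
{\par\medskip\noindent\textbf{Proof}\par\smallskip\noindent}
{\par\hfill$\blacksquare$\par\medskip}

\title{On the separation cut-off phenomenon\\ for the Ising dynamics on large tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

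\begin{document}
\maketitle

\begin{abstract}
For the heat-bath dynamics of the ferromagnetic Ising model on $(\ZZ/n\ZZ)^d$, the convergence in separation is shown to take place in a bounded window around $d\ln(n)/\lambda$, where $\lambda$ is the limit of the spectral gaps, with a Gumbel profile from the constant configurations. This holds in every dimension, for all temperatures and fields outside the half-line $\{h=0,\ \beta\geq\beta_c\}$. In the same range, the running time of coupling from the past has Gumbel fluctuations, as Collevecchio, El\c{c}i, Garoni and Weigel conjectured above the critical temperature. Following the strategy used for spheres in \cite{ACM}, the proof estimates the covering time of a set-valued dual process. Our estimate relies on test functions with small second differences.
\end{abstract}

{\small
\noindent\textbf{Keywords:} Stochastic Ising model, strong stationary times, separation discrepancy, absorption times, coupling from the past, Gumbel law.
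\par\smallskip
\noindent\textbf{MSC2020:} primary: 60K35, secondary: 60J27 82C20 60F05 37A25.}

\section{Introduction}

Fix $d\geq1$, $\beta>0$ and $h\in\RR$. On the torus $V:=(\ZZ/n\ZZ)^d$, which has $N:=n^d$ sites, consider the Ising measure
\[
\forall\, x\in\Omega:=\{-1,1\}^V,\qquad
\mu(x)\ \propto\ \exp\Big(\beta\sum_{u\sim v}x(u)x(v)+h\sum_v x(v)\Big).
\]
In its heat-bath dynamics, each spin is resampled at rate 1 from its conditional law given the others. Let $(P_t)_{t\geq0}$ be the semigroup and $\lambda_n$ its spectral gap.

The approach to equilibrium is well understood in total variation. Lubetzky and Sly \cite{LS1} proved a cut-off at time $d\ln(n)/(2\lambda)$, with $\lambda=\lim\lambda_n$, under strong spatial mixing. They later obtained a bounded window for $h=0$ and every $\beta$ below the critical value $\beta_c$ \cite{LS2}. Recent advances, such as \cite{PS,YS}, also concern total variation. Here we are interested in the separation discrepancy
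\[
\fs_y(t):=\max_{x\in\Omega}\Big(1-\frac{P_t(y,x)}{\mu(x)}\Big).
\]
By reversibility, the above results place the separation mixing time asymptotically between $d\ln(n)/(2\lambda)$ and $d\ln(n)/\lambda$. They do not decide whether there is a cut-off, since Hermon, Lacoin and Peres \cite{HLP} showed that neither kind of cut-off implies the other. Separation cut-offs are known for birth and death chains \cite{DSC}, for the exclusion process on a segment \cite{Lac} and for spherical Brownian motions \cite{ACM}, and several profiles were computed recently \cite{CP,FN}. We know of no such result for the Ising model on tori, for any $\beta>0$.

A related question concerns the running time of the coupling from the past of Propp and Wilson \cite{PW}. Collevecchio, El\c{c}i, Garoni and Weigel \cite{CEGW} conjectured that it is asymptotically Gumbel distributed, with a standard deviation equivalent to a universal multiple of the relaxation time. They considered the random-cluster dynamics and also the Ising dynamics above the critical temperature. For the latter, the closest work we know is the thesis of Hyndman \cite{Hyn}, which deals with the cycle and with small $\beta$.

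We answer both questions for the Ising model under the sole assumption, in force throughout, that
\begin{equation}\label{range}
h\neq0\qquad\hbox{or}\qquad\beta<\beta_c .
\end{equation}
The plan has two parts, the first borrowed from Arnaudon, Coulibaly-Pasquier and Miclo \cite{ACM} and the second with a parallel in their work: (1) write the separation as the tail of the covering time of a set-valued dual process, the equality being due to an ``opposite pole'', and (2) estimate this absorption time without diagonalizing the generator, through test functions whose second derivatives are under control. On the sphere, the dual process reduces to a one-dimensional diffusion. No such reduction is available here, and most of the work goes into (2).

\medskip
Let us describe the dual process, which is the one behind the perfect sampling algorithm of Fill \cite{Fill,FMMR}. Write $p_v(x)$ for the conditional probability under $\mu$ that the spin at $v$ is $+1$, given the other spins of $x$. It is an increasing function of the spins adjacent to $v$. The \emph{updates} are the points $(v,s,U)$ of a Poisson process of unit intensity on $V\times\RR\times[0,1]$. At time $s$, the spin at $v$ becomes $+1$ if the mark $U$ is at most $p_v$, and $-1$ otherwise. Let $\Psi_t:\Omega\to\Omega$ be the increasing random map obtained by performing the updates of $[-t,0]$ in chronological order. Denoting by $\pl$ and $\mi$ the two constant configurations, set
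\[
\tau_n:=\inf\{t\geq0:\Psi_t\hbox{ is constant}\}=\inf\{t\geq0:\Psi_t(\pl)=\Psi_t(\mi)\}.
\]
Under the underlying probability $\PP$, this is the time of Propp and Wilson.

Let $X$ be the stationary process driven by the updates, so that $X(-t)$ has law $\mu$ and is independent of the updates after $-t$. Put $\PP_y:=\PP[\,\cdot\,|X(0)=y]$. Under $\PP_y$, the process $Y(t):=X(-t)$ is the heat-bath dynamics started at $y$. Given the updates of $[-t,0]$, the law of $Y(t)$ is $\mu$ conditioned on the set
\[
D(t):=\Psi_t^{-1}(\{y\}).
\]
The process $D$ starts from $\{y\}$ and is absorbed in $\Omega$ at time $\tau_n$, which is thus a strong stationary time for $Y$, see Diaconis and Fill \cite{DF}. What we need from this can be checked directly: for all $x,y\in\Omega$,
\begin{equation}\label{sst}
\PP_y[\tau_n\leq t]=\frac{\PP[\Psi_t\equiv y]}{\mu(y)}\leq\frac{P_t(x,y)}{\mu(y)}=\frac{P_t(y,x)}{\mu(x)},
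\end{equation}
so that $\fs_y(t)\leq\PP_y[\tau_n>t]$.

\begin{rem}\label{sharp}
When $y=\mi$, the role of the opposite pole is played by $\pl$. Indeed, $\Psi_t(\pl)=\mi$ forces $\Psi_t\equiv\mi$, so \eqref{sst} is an equality for $x=\pl$. Exchanging the poles and using reversibility, we get
\[
\fs_\mi(t)=\fs_\pl(t)=\PP_\mi[\tau_n>t].
\]
The two questions above are therefore about the same random variable, under $\PP_\mi$ and under $\PP$.
\end{rem}

From now on, constants depend only on $d,\beta,h$, unless a subscript says otherwise. Those denoted $c$ and $C$ are positive and may change from line to line. The first result gives the separation profile.

\begin{theo}\label{theo1}
The spectral gaps $\lambda_n$ converge to some $\lambda\in(0,1]$, and there exists $\kappa>0$ such that
\[
\sup_{t\geq0}\Big|1-\fs_\mi(t)-\exp\big(-\kappa n^de^{-\lambda t}\big)\Big|=O(n^{-c}).
\]
\end{theo}

No other initial configuration is slower by more than a bounded time:

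\begin{theo}\label{theo2}
For $r\in\RR$, put $t_n(r):=(d\ln(n)+r)/\lambda$. Then
\[
1-\exp(-\kappa e^{-r})\leq\liminf_{n\to\infty}\max_{y\in\Omega}\fs_y(t_n(r))
\leq\limsup_{n\to\infty}\max_{y\in\Omega}\fs_y(t_n(r))\leq Ce^{-r}.
\]
In particular, the worst-case separation has a cut-off at $d\ln(n)/\lambda$, with a window of order 1.
\end{theo}

Here is the counterpart for coupling from the past.

\begin{theo}\label{theo3}
There exists $\kappa_*>0$ such that
\[
\sup_{t\geq0}\Big|\PP[\tau_n\leq t]-\exp\big(-\kappa_* n^de^{-\lambda t}\big)\Big|=O(n^{-c}).
\]
\end{theo}

\begin{cor}\label{cor1}
With $\gamma$ the Euler constant, we have for large $n$,
\[
\EE[\tau_n]=\frac{d\ln(n)+\ln(\kappa_*)+\gamma}{\lambda}+o(1),\qquad
\sqrt{\mathrm{Var}(\tau_n)}\sim\frac{\pi}{\sqrt6}\,\frac1{\lambda_n}.
\]
The same holds under $\PP_\mi$, with $\kappa$ in place of $\kappa_*$.
\end{cor}

In \cite{CEGW}, time is measured by the number $M_n$ of updates needed for coalescence. In law, $N\tau_n$ is a sum of $M_n$ standard exponential variables independent of $M_n$, so that $\EE[(\tau_n-M_n/N)^2]=\EE[\tau_n]/N\to0$. Hence the Gumbel limit and the moment asymptotics also hold for $M_n/N$. We do not treat the random-cluster dynamics or the half-line excluded by \eqref{range}, and we do not identify the worst-case profile in Theorem \ref{theo2}.

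\medskip
Assumption \eqref{range} enters through a single known estimate. Under \eqref{range} the Ising model is weakly mixing: the magnetizations at the center of a cube under the $+$ and $-$ boundary conditions differ by a quantity exponentially small in the side of the cube. See \cite{ABF,DCT} for $h=0$ and Ott \cite{Ott} for $h\neq0$. Martinelli and Olivieri \cite{MO} proved that for attractive dynamics, weak mixing implies exponential ergodicity in infinite volume. Thus for the dynamics on $\ZZ^d$,
\begin{equation}\label{erg}
\forall\, t\geq0,\qquad \psi(t):=\PP[\Psi_t(\pl)(0)\neq\Psi_t(\mi)(0)]\leq Ce^{-ct}.
\end{equation}

The picture behind the proofs is the following. Shortly before absorption, $\Psi_t(\pl)$ and $\Psi_t(\mi)$ differ only on a few small clusters, far from each other. One cluster survives up to time $t$ with probability about $e^{-\lambda t}$, and two distant ones with probability about $e^{-2\lambda t}$. So the distant second differences of a test function should decay twice as fast as its first differences.

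The next section gives a local description of the updates, under $\PP$ and under $\PP_y$. Section \ref{second} turns the above picture into an expansion of absorption probabilities which is uniform in $n$. Section \ref{small} applies it to tori which are small compared with the time. Section \ref{large} passes to large tori and proves Theorems \ref{theo1} and \ref{theo3}. The comparison with tori of polylogarithmic side is an idea of \cite{LS1}. The last section deals with general initial configurations.

\section{Corresponding local fields}\label{local}

The event $\{X(0)=y\}$ has a probability exponentially small in $N$. The purpose of this section is to see that conditioning on it nevertheless preserves locality.

We treat several cases together, indexed by $\alpha\in\Omega\cup\{*\}$. For $t\geq0$ and $v\in V$, let $\xi_v$ be the indicator of
\[
\begin{array}{ll}
\{\Psi_t(\pl)(v)\neq y(v)\}\ \hbox{ under }\PP_y,&\hbox{if }\alpha=y\in\Omega,\\[1mm]
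\{\Psi_t(\pl)(v)\neq\Psi_t(\mi)(v)\}\ \hbox{ under }\PP,&\hbox{if }\alpha=*.
\end{array}
\]
Let $S_n^\alpha(t)$ be the probability that $\xi_v=1$ for some $v$. In particular,
\[
S_n^\mi(t)=\fs_\mi(t),\qquad S_n^*(t)=\PP[\tau_n>t].
\]
Write $|u-v|$ for the $\ell^\infty$ distance and $B(v,R)$ for its closed balls, and set $c_0:=(2d+1)e^2$.

\begin{pro}\label{proloc}
Let $t\geq1$, $R:=\lceil c_0t\rceil$ and $n\geq20R$. The field $\xi$ can be constructed from i.i.d.\ data indexed by $V$, together with a $\{0,1\}$-valued field $\xi'$, in such a way that
\[
\forall\, v\in V,\qquad \PP[\xi_v\neq\xi'_v]\leq2(2R+1)^de^{-R}
\]
and $\xi'_v$ is a function of the data in $B(v,2R)$ and, if $\alpha=y$, of the restriction of $y$ to $B(v,2R+1)$. Up to translation, this function is the same for all $v$ and $n$.
\end{pro}

We first recall the usual bound on the speed of propagation. Fix a time interval of length $t$. An \emph{$R$-chain from $u$} is a sequence of $R$ updates of this interval, with increasing or decreasing times, whose sites form a nearest neighbor path starting at $u$ or at a neighbor of $u$.

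\begin{lem}\label{chain}
The existence of an $R$-chain from $u$ depends only on the updates in $B(u,R)$. It has probability at most $2e^{-R}$ when $R\geq c_0t$. If there is no such chain, then during the whole interval and for any initial configuration:
\begin{itemize}
\item[(i)] the spins at $u$ and at its neighbors are not affected by deleting updates or changing initial spins outside $B(u,R)$;
\item[(ii)] changing the initial spin at $u$ has no effect outside $B(u,R)$.
\end{itemize}
\end{lem}
\begin{proof}
The mean number of $R$-chains from $u$ is at most $2(2d+1)^Rt^R/R!\leq2((2d+1)et/R)^R$. A spin is determined by its last update and by the neighboring spins just before it. Iterating this backward in time produces chains with decreasing times, which gives (i). A discrepancy can only be created at an updated site adjacent to an existing discrepancy, which gives (ii).
\end{proof}

We can now prove Proposition \ref{proloc}. For $\alpha=*$, the datum of a site is the set of its updates in $[-t,0]$.

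For $\alpha=y$, condition first on the sites and times of the updates. Since each single-site kernel is reversible, $X$ read backward is a Markov chain with the same kernels in the opposite order. Given also the trajectory of $X$, the marks are independent. Each one is uniform on $[0,p_v]$ or on $(p_v,1]$, according to whether it produced a $+1$ or a $-1$. So the updates under $\PP_y$ can be generated as follows. Take a Poisson process of points $(v,s,U',W)$ with unit intensity on $V\times[0,t]\times[0,1]^2$. These are the data. Run $Y$ from $y$ with the updates $(v,s,U')$. To each point associate the update $(v,-s,U)$, where, with $p:=p_v(Y(s-))$,
\[
U:=\begin{cases}pW&\hbox{if }Y(s-)(v)=+1,\\ p+(1-p)W&\hbox{otherwise.}\end{cases}
\]

In both cases, define $\xi'_v$ by the same recipe as $\xi_v$, after deleting all the points outside $B(v,2R)$. Suppose there is no $R$-chain from any site of $B(v,R)$. By Lemma \ref{chain}(i) applied to $Y$, the deletion does not modify the marks $U$ in $B(v,R)$. By the same statement applied to $\Psi_t$, it does not modify $\xi_v$. A union bound completes the proof of Proposition \ref{proloc}.

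\section{Second difference arguments for absorption}\label{second}

Ordered pairs $z=(x,x')$, with $x\geq x'$, form the product space $\{(+,+),(+,-),(-,-)\}^V$. A site in the state $(+,-)$ is a \emph{discrepancy}, and $\Delta(z)$ is the number of discrepancies. Applying the same updates to $x$ and $x'$ defines a Markov semigroup $(Q_t)_{t\geq0}$, for which $\{\Delta=0\}$ is absorbing.

There is a constant $\varepsilon_0>0$ such that an update produces each of $(+,+)$ and $(-,-)$ with probability at least $\varepsilon_0$. Since $\beta>0$, we may also assume that it produces $(+,-)$ with probability at least $\varepsilon_0$ when the site is adjacent to a discrepancy. In particular, the chain is irreducible on $\{\Delta\geq1\}$.

Our test functions form the space $\cF$ of translation invariant functions of $z$ vanishing on $\{\Delta=0\}$. It is preserved by $Q_t$. For $F\in\cF$, set
\[
\|F\|:=\max_{\Delta(z)\geq1}|F(z)|/\Delta(z).
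\]
The Perron--Frobenius theorem provides a number $\lambda'_n$, a function $\Phi\in\cF$ and a measure $\nu$, both positive on $\{\Delta\geq1\}$, such that on this set
\[
Q_t\Phi=e^{-\lambda'_nt}\Phi,\qquad \nu Q_t=e^{-\lambda'_nt}\nu,\qquad\|\Phi\|=1,\qquad\nu(\Phi)=1.
\]
In fact $\lambda'_n=\lambda_n$. Indeed, a non-constant eigenfunction $f$ of $P_t$ gives the eigenfunction $f(x)-f(x')$ of $Q_t$, so $\lambda_n\geq\lambda'_n$. Conversely, $\Delta$ is of the form $f(x)-f(x')$, so $Q_t\Delta$ decays at least at the rate $\lambda_n$. As $Q_t\Delta\geq e^{-t}\Delta$, we also have $\lambda_n\leq1$.

This section is devoted to the following estimate, in which the constants do not depend on $n$.

\begin{pro}\label{promain}
The sequence $(\lambda_n)$ converges to some $\lambda\in(0,1]$. There exists $\delta\in(0,1)$ such that for all large $n$, we have $c\Delta\leq\Phi\leq\Delta$ and
\[
\forall\, F\in\cF,\ \forall\, t\geq0,\qquad
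\big\|Q_tF-e^{-\lambda_nt}\nu(F)\Phi\big\|_\infty\leq Cn^{2d+1}\|F\|_\infty\,e^{-(\lambda_n+\delta)t}.
\]
\end{pro}

For small $\beta$, the bottom of the spectrum of the infinite volume dynamics was isolated by Minlos \cite{Min} with perturbation expansions. We rely instead on an upper bound on second differences, in the style of Doeblin and Fortet \cite{DoF} and Lasota and Yorke \cite{LY}, and on a lower bound of Doeblin type.

\medskip
Let $A,A'\subset V$ be disjoint. A \emph{square over $(A,A')$} is a family of pairs $(z^{ij})_{i,j\in\{0,1\}}$ which coincide outside $A\cup A'$, whose restriction to $A$ depends only on $i$ and whose restriction to $A'$ depends only on $j$. The associated second difference is
\[
\square F:=F(z^{11})-F(z^{10})-F(z^{01})+F(z^{00}).
\]
Let $[F]$ be the least constant such that $|\square F|\leq[F]\,|u-v|^{-d-1}$ for all $u\neq v$ and all squares over $(\{u\},\{v\})$. Changing one site at a time, we get for any square over $(A,A')$,
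\begin{equation}\label{tel}
|\square F|\leq[F]\sum_{u\in A,\,v\in A'}|u-v|^{-d-1}\leq\frac{C[F]\,|A|}{\mathrm{dist}(A,A')}.
\end{equation}
Let $\Lip(F)$ be the largest variation of $F$ when a single site $u$ is modified. Comparing with the situation where all the sites outside $B(u,R)$ are in the state $(-,-)$, we deduce from \eqref{tel} that
\begin{equation}\label{lip}
\forall\, R\geq1,\qquad \Lip(F)\leq C[F]/R+2(2R+1)^d\|F\|.
\end{equation}

First differences are governed by $g_n(t):=\|Q_t\Delta\|$, which is the norm of $Q_t$ on $(\cF,\|\cdot\|)$. Interpolating monotonically between $x'$ and $x$ shows that $g_n(t)$ is the maximum of $Q_t\Delta(z)$ over the pairs with a single discrepancy. By Lemma \ref{chain}, it is bounded uniformly in $n$ on bounded time intervals, and converges to the analogous supremum $g(t)$ on $\ZZ^d$. The function $g$ is submultiplicative. Moreover, with $R=\lceil c_0t\rceil$,
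\[
e^{-t}\leq g(t)\leq(2R+1)^d\psi(t)+2\sum_{k\geq R}(2k+3)^de^{-k}.
\]
By \eqref{erg} and Fekete's lemma, we can define
\begin{equation}\label{lambda}
\lambda:=-\lim_{t\to\infty}\frac{\ln g(t)}t\in(0,1],\qquad\hbox{and then}\qquad\forall\, t\geq0,\quad g(t)\geq e^{-\lambda t}.
\end{equation}

\subsection{The upper bound}

The point of the next result is that $g_n(T)$ appears squared.

\begin{lem}\label{up}
For any $T\geq1$, there exists $C_T$ such that for all $n\geq3$ and $F\in\cF$,
\[
[Q_TF]\leq2^{d+4}g_n(T)^2[F]+C_T\|F\|.
\]
\end{lem}
\begin{proof}
Let $(z^{ij})$ be a square over $(\{u\},\{v\})$ and put $l:=|u-v|$. Let $Z^{ij}$ be the image of $z^{ij}$ by $\Psi_T$. When two pairs differ at one site, their images differ on average at no more than $2g_n(T)$ sites. Hence $|\square Q_TF|\leq4g_n(T)\Lip(F)$, and we use this bound for $l\leq5(c_0T+1)$.

For larger $l$, put $R:=\lfloor l/5\rfloor$. Let $G_u$ be the event that there is no $R$-chain from any site of $B(u,R)$. Define $G_v$ similarly, and set $G:=G_u\cap G_v$. Let $A$ be the set where $Z^{10}$ and $Z^{00}$ differ, and $A'$ the set where $Z^{01}$ and $Z^{00}$ differ.

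\smallskip
$\bullet$ On $G$, Lemma \ref{chain}(ii) shows that $Z^{ij}$ does not depend on $i$ outside $B(u,R)$, nor on $j$ outside $B(v,R)$. So $(Z^{ij})$ is a square over $(A,A')$, and these sets are at distance at least $l/2$. By \eqref{tel}, the corresponding second difference of $F$ is at most $(2/l)^{d+1}[F]\,|A|\,|A'|$ in absolute value. By Lemma \ref{chain}(i), the variables $|A|\mathbf 1_{G_u}$ and $|A'|\mathbf 1_{G_v}$ depend on the updates of the disjoint balls $B(u,2R)$ and $B(v,2R)$. Therefore
\[
\EE\big[|A|\,|A'|\mathbf 1_G\big]\leq4g_n(T)^2.
\]

$\bullet$ Outside $G$, we bound separately the two quantities $|F(Z^{1j})-F(Z^{0j})|$. Each is at most $\Lip(F)$ times a number of sites whose second moment is bounded in terms of $T$, again by Lemma \ref{chain}(ii). Since $\PP[G^c]\leq4(2R+1)^de^{-R}$, the Cauchy--Schwarz inequality bounds this contribution by $C_T\,l^{-d-1}\Lip(F)$.

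\smallskip
Altogether, $[Q_TF]\leq2^{d+3}g_n(T)^2[F]+C_T\Lip(F)$. It remains to apply \eqref{lip}, with a radius so large that the additional coefficient of $[F]$ is less than $e^{-2T}\leq g_n(T)^2$.
\end{proof}

\subsection{The lower bound}

A non-negative test function with moderate second differences becomes comparable to $\Delta$ after one unit of time:

\begin{lem}\label{low}
For any $K>0$, there exist $c_K>0$ and $n_K$ such that for $n\geq n_K$, every $F\in\cF$ with $F\geq0$ and $[F]\leq K\|F\|$ satisfies
\[
Q_1F\geq c_K\|F\|\,\Delta.
\]
\end{lem}
\begin{proof}
Assume $\|F\|=1$. To \emph{erase} a discrepancy is to replace it by $(-,-)$. We write $z^W$ for the pair obtained from $z$ by erasing the discrepancies outside $W$.

\smallskip
$\bullet$ We first find a bounded pattern on which $F$ is large. Choose $z$ with $F(z)=\Delta(z)=:m\geq1$ and list its discrepancies $v_1,\dots,v_m$. For $W\subset V$ we have
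\[
F(z^W)=\sum_{i\,:\,v_i\in W}e_i(W),\qquad
e_i(W):=F\big(z^{W\cap\{v_1,\dots,v_i\}}\big)-F\big(z^{W\cap\{v_1,\dots,v_{i-1}\}}\big).
\]
For $v_i\in W$, \eqref{tel} gives $|e_i(W)-e_i(V)|\leq CK/\mathrm{dist}(v_i,W^c)$. Summing over all the balls of radius $R$, we obtain
\[
\sum_{w\in V}F\big(z^{B(w,R)}\big)\geq(1-CK\epsilon_R)(2R+1)^dm=(1-CK\epsilon_R)\sum_{w\in V}\Delta\big(z^{B(w,R)}\big),
\]
where $\epsilon_R$ is the average of $1/\mathrm{dist}(\cdot,B(0,R)^c)$ over $B(0,R)$. As $\epsilon_R\to0$, we can fix $R$, depending on $K$, with $CK\epsilon_R\leq1/2$. By translation invariance, there is then a pair $z_*$, with all its discrepancies in $B(0,R)$, such that $F(z_*)\geq1/2$.

\smallskip
$\bullet$ Next, occurrences of this pattern add up. For $R'>R$, say that a pair \emph{shows the pattern at $w$} if it coincides on $B(w,R')$ with the translate of $z_*$ by $w$. In this case, by \eqref{tel}, erasing its discrepancies in $B(w,R)$ decreases $F$ by at least
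\[
\frac12-\frac{CK(2R+1)^d}{R'-R}.
\]
Fix $R'$ so that this is at least $1/4$, and let $n>2R'+1$. Since $F\geq0$, a pair showing the pattern on $k$ disjoint balls satisfies $F\geq k/4$.

\smallskip
$\bullet$ Finally, start from any pair $z$. We can select at least $\Delta(z)/(4R'+1)^d$ discrepancies $w$ whose balls $B(w,R')$ are disjoint. For such a $w$, ask that during one unit of time the updates in $B(w,R')$ be exactly the following. First, each site other than $w$ is updated once, in order of graph distance from $w$, and becomes a discrepancy. Then each site which is not a discrepancy in the pattern is updated once more and takes its prescribed value. Given the sites and times of all the updates, each required outcome has probability at least $\varepsilon_0$ conditionally on the earlier marks. So the pattern is shown at $w$ at time 1 with a probability bounded below in terms of $K$. Taking expectations in the previous point gives the result.
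\end{proof}

\subsection{The contraction}

We now combine the two bounds to prove Proposition \ref{promain}. By \eqref{lambda}, we can fix $T\geq1$ such that
\[
2^{d+4}g(T)^2<\vartheta:=e^{-\lambda T}/8.
\]
Lemma \ref{up} provides a constant $C_1$ such that for large $n$,
\begin{equation}\label{LY}
\forall\, F\in\cF,\qquad[Q_TF]\leq\vartheta[F]+C_1\|F\|.
\end{equation}

\begin{lem}\label{gap}
We have $\lim_{n\to\infty}\lambda_n=\lambda$.
\end{lem}
\begin{proof}
From $e^{-\lambda_nt}=\|Q_t\Phi\|\leq g_n(t)$, we get $\liminf\lambda_n\geq\lambda$.

By \eqref{lambda}, the sequence $(2\vartheta)^{-k}g(kT)$ diverges. So there are infinitely many $k$ such that $g(jT)\leq(2\vartheta)^{j-k}g(kT)$ for all $j\leq k$. Fix one of them. Since $[\Delta]=0$, iterating \eqref{LY} gives, for $n$ large in terms of $k$,
\[
[Q_{kT}\Delta]\leq C_1\sum_{j<k}\vartheta^{k-1-j}g_n(jT)\leq\frac{2C_1}{\vartheta}\,\|Q_{kT}\Delta\|.
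\]
Lemma \ref{low} yields $Q_{kT+1}\Delta\geq c\,g_n(kT)\Delta$, with $c$ independent of $k$. Integrating against $\nu$, we find $e^{-\lambda_n(kT+1)}\geq c\,g_n(kT)$. Letting $n$ and then $k$ tend to infinity gives $\limsup\lambda_n\leq\lambda$.
\end{proof}

Set $M:=e^{\lambda_nT}Q_T$. By \eqref{LY} and Lemma \ref{gap}, for large $n$,
\begin{equation}\label{LY2}
\forall\, F\in\cF,\qquad[MF]\leq\tfrac14[F]+C_1\|F\|.
\end{equation}
As $M\Phi=\Phi$, this implies $[\Phi]\leq2C_1$. Lemma \ref{low} then gives $\Phi=e^{\lambda_n}Q_1\Phi\geq c_1\Delta$ for some constant $c_1>0$. Introduce the norm
\[
\mathcal N(F):=\max\Big(\max_{\Delta\geq1}\frac{|F|}{\Phi},\ \frac{[F]}{4C_1}\Big).
\]

\begin{lem}\label{contr}
There exists $\eta\in(0,1/2]$ such that for large $n$, every $F\in\cF$ with $\nu(F)=0$ satisfies $\mathcal N(MF)\leq(1-\eta)\mathcal N(F)$.
\end{lem}
\begin{proof}
Assume $\mathcal N(F)=1$. Then $\|F\|\leq1$, and \eqref{LY2} gives $[MF]\leq2C_1$. The functions $F_\pm:=\Phi\pm F$ are non-negative, with $[F_\pm]\leq6C_1$. Since $\nu(F_\pm)=\nu(\Phi)$, each of them is at least $\Phi$ at some point of $\{\Delta\geq1\}$, so $\|F_\pm\|\geq c_1$. By Lemma \ref{low}, we have $Q_1F_\pm\geq\eta\Delta\geq\eta\Phi$ for some constant $\eta\in(0,1/2]$. Hence $\Phi\pm MF=MF_\pm\geq\eta\Phi$, which means $|MF|\leq(1-\eta)\Phi$.
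\end{proof}

For any $F\in\cF$, we have $\|F\|\leq\|F\|_\infty$, $[F]\leq4n^{d+1}\|F\|_\infty$ and $|\nu(F)|\leq\|F\|_\infty/c_1$. Thus $\mathcal N(F-\nu(F)\Phi)\leq Cn^{d+1}\|F\|_\infty$. Apply Lemma \ref{contr} $\lfloor t/T\rfloor$ times, and note that the operators $e^{\lambda_ns}Q_s$ do not increase $\max|F|/\Phi$. We get
\[
\big|e^{\lambda_nt}Q_tF-\nu(F)\Phi\big|\leq Cn^{d+1}\|F\|_\infty(1-\eta)^{\lfloor t/T\rfloor}\Phi.
\]
Since $\Phi\leq n^d$, Proposition \ref{promain} is proved.

\section{Absorption on small tori}\label{small}

We next expand the probabilities $S^\alpha_n(t)$. The expansion is informative when $t$ is much larger than a power of $\ln(n)$. Put $\ell_n:=(\ln n)^{d+4}$.

\begin{pro}\label{prosmall}
For large $n$ and all $\alpha\in\Omega\cup\{*\}$, there exists $a_n(\alpha)\in[0,e^{\ell_n}]$ such that
\[
\forall\, t\geq\ell_n,\qquad\big|S_n^\alpha(t)-a_n(\alpha)e^{-\lambda_nt}\big|\leq e^{\ell_n}e^{-(\lambda_n+\delta)t}.
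\]
Furthermore, $a_n(\mi)\geq c$ and $a_n(*)\geq c$.
\end{pro}

For $\alpha=y$, the natural test function has size $1/\mu(y)$, which is too large for Proposition \ref{promain}. It must first be smoothed, so we need a bound on
\[
L(s):=\ln\max_{x,y\in\Omega}\frac{P_s(x,y)}{\mu(y)}.
\]
We start with a regularity estimate, of a kind used by Salez \cite{Sal}.

\begin{lem}\label{reg}
There exists $C_2\geq1$ such that $P_s(x,y)\leq C_2N\,P_s(x',y)$ for all $s\geq1$, all $y$, and all $x,x'$ differing at one site.
\end{lem}
\begin{proof}
By the semigroup property, we can take $s=1$. Let $K$ be the kernel of one update at a uniform site, so that $K(x',x)\geq\varepsilon_0/N$. Let $J$ be the number of updates in $[-1,0]$, a Poisson variable of mean $N$. From $P_1=\EE[K^J]$ we get
\[
\frac{\varepsilon_0}NP_1(x,y)\leq KP_1(x',y)=\frac1N\,\EE[J\,|\,\Psi_1(x')=y]\,P_1(x',y).
\]
Looking at the last update of each site shows that $P_1(x',y)\geq((1-e^{-1})\varepsilon_0)^N$. By Jensen's inequality, the conditional expectation is at most $\ln(\EE[e^J]/P_1(x',y))\leq CN$.
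\end{proof}

\begin{lem}\label{unif}
There exists $s_n=O((\ln n)^{d+3})$ such that $L(s_n)=O((\ln n)^{d+1})$.
\end{lem}
\begin{proof}
By \eqref{erg}, we can choose $T'$ of order $\ln(n)$ such that $\psi(T')+2e^{-R}\leq1/(eN)$, where $R:=\lceil c_0T'\rceil$. Let $E_v$ be the event that there is an $R$-chain from $v$ or that $\Psi_{T'}(\pl)(v)\neq\Psi_{T'}(\mi)(v)$. By Lemma \ref{chain}, it depends only on the updates in $B(v,R)$, and for large $n$ its probability is at most $1/(eN)$. Set $b:=(4R+1)^d$. Among $kb$ sites, one can find $k$ whose balls of radius $R$ are disjoint. Hence for any integer $k\geq1$,
\begin{equation}\label{tail}
\PP\big[\Delta(\Psi_{T'}(\pl),\Psi_{T'}(\mi))\geq kb\big]\leq N^k(eN)^{-k}=e^{-k}.
\end{equation}

Let $a:=b\ln(C_2N)$ and $j:=\lceil2a\rceil$. Fix $x,y\in\Omega$ and $s\geq1$, and write $f_u:=P_u(\cdot,y)/\mu(y)$. Use the same updates to run a process $X'$ from $x$ and a stationary process $X$, during $j$ consecutive intervals of length $T'$. Let $I$ be the index of the first interval whose update map leaves fewer than $kb$ discrepancies between $\pl$ and $\mi$, with $I=\infty$ if there is none. By \eqref{tail} and independence, $\PP[I=\infty]\leq e^{-jk}$. On $\{I=i\}$, monotonicity shows that $X'(iT')$ and $X(iT')$ differ at fewer than $kb$ sites. The Markov property and Lemma \ref{reg} give
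\begin{align*}
f_{s+jT'}(x)&\leq\sum_{i=1}^j\EE\big[\mathbf 1_{I=i}\,f_{s+(j-i)T'}(X'(iT'))\big]+e^{L(s)-jk}\\
&\leq e^{ka}\sum_{i=1}^j\EE\big[\mathbf 1_{I=i}\,f_{s+(j-i)T'}(X(iT'))\big]+e^{L(s)-jk}.
\end{align*}
The last sum is at most $\EE[f_s(X(jT'))]=1$. With $k:=\lfloor L(s)/j\rfloor+1$, we find
\[
L(s+jT')\leq L(s)/2+a+1.
\]
Since $L(1)\leq CN$, after $O(\ln n)$ iterations we have $L\leq2a+3$. It remains to note that $a$ and $j$ are of order $(\ln n)^{d+1}$.
\end{proof}

Let us deduce Proposition \ref{prosmall}. For $\alpha=*$, we have $S_n^*(t)=Q_tF(\pl,\mi)$ with $F:=\mathbf 1_{\Delta\geq1}$, and Proposition \ref{promain} applies at once. For $\alpha=y$,
\[
S^y_n(t)=\sum_{x\in\Omega}\mu(x)\,Q_tH(\pl,x),\qquad\hbox{where}\qquad H(x,x'):=\frac{\mathbf 1_{x'=y,\ x\neq x'}}{\mu(y)}.
\]
As $\mu$ and $\pl$ are translation invariant, $H$ can be replaced by its average over translations, $\bar H\in\cF$. The function $F:=Q_{s_n}\bar H$ satisfies $0\leq F\leq e^{L(s_n)}$. Proposition \ref{promain}, applied to $F$ at time $t-s_n$, gives the expansion with
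\[
a_n(y):=e^{\lambda_ns_n}\nu(F)\sum_x\mu(x)\Phi(\pl,x).
\]
By Lemma \ref{unif}, both this coefficient and the prefactor of the error are $\exp(O((\ln n)^{d+3}))$.

Finally, separation and coupling both bound total variation. In view of Remark \ref{sharp}, $2S_n^\mi(t)$ and $S_n^*(t)$ are therefore both at least
\[
\|P_t(\pl,\cdot)-P_t(\mi,\cdot)\|_{\mathrm{tv}}\geq\frac{Q_t\Delta(\pl,\mi)}N\geq e^{-\lambda_nt}\,\frac{\Phi(\pl,\mi)}N\geq c\,e^{-\lambda_nt}.
\]
Letting $t$ tend to infinity gives the lower bounds on $a_n(\mi)$ and $a_n(*)$.

\section{From small to large tori}\label{large}

The cut-off occurs at times of order $\ln(n)$, too early for Proposition \ref{prosmall}. We will express $S_n^\alpha(t)$ through a density of surviving clusters which does not depend on $n$, and then evaluate this density on a torus of side about $t^2$.

Take $t$ large, $R:=\lceil c_0t\rceil$ and $n\geq t^2$, and let $\xi'$ be the field of Proposition \ref{proloc}. With $\prec$ the lexicographic order of $\ZZ^d$, call $v$ a \emph{leader} if $\xi'_v=1$ and $\xi'_{v+w}=0$ for all $w\prec0$ with $|w|\leq4R$. Let $\theta_t(\alpha)$ be the probability that $0$ is a leader. It does not depend on $n$, and for $\alpha=y$ it depends only on the restriction of $y$ to $B(0,7R)$. The mean number of leaders is
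\[
m^*_n(t):=N\theta_t(*),\qquad m_n^y(t):=\sum_{v\in V}\theta_t\big(y(v+\cdot)\big).
\]

\begin{lem}\label{poisson}
For all large $t$, all $n\geq t^2$ and all $\alpha$,
\[
\big|1-S_n^\alpha(t)-\exp(-m_n^\alpha(t))\big|\leq Ne^{-3\lambda t/2}.
\]
\end{lem}
\begin{proof}
Let $q$ be the largest value of $\PP[\xi'_0=1]$ over $\alpha$. It does not depend on $n$, so it can be computed on the torus of side $\lceil t^2\rceil$. Propositions \ref{proloc} and \ref{prosmall} and Lemma \ref{gap} give $q\leq e^{-\lambda t+o(t)}$.

We use Theorem 1 of Arratia, Goldstein and Gordon \cite{AGG}. It implies that for finitely many Bernoulli variables $\eta_v$, each independent of $(\eta_u)_{u\notin B_v}$ for some set $B_v\ni v$,
\[
\Big|\PP\Big[\sum_v\eta_v=0\Big]-e^{-\sum_v\EE[\eta_v]}\Big|\leq\sum_v\sum_{u\in B_v}\EE[\eta_u]\EE[\eta_v]+\sum_v\sum_{u\in B_v\setminus\{v\}}\EE[\eta_u\eta_v].
\]
Let $\eta_v$ indicate that $v$ is a leader, and take $B_v:=B(v,12R)$. Two distinct leaders $u,v$ are at distance larger than $4R$, and then $\xi'_u$ and $\xi'_v$ are independent. So each term on the right is at most $q^2$, and the total is at most $CNR^dq^2$.

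Suppose now that $\xi'_v=1$ for some $v$, although there is no leader. Lifting to $\ZZ^d$, we get an infinite $\prec$-decreasing sequence starting from $v$, with steps of length at most $4R$, along which $\xi'=1$. Its first point outside $B(v,4R)$ lies in $B(v,8R)$. Thus $\xi'=1$ at two sites of the torus whose distance belongs to $(4R,8R]$, an event of probability at most $CNR^dq^2$.

Lastly, $\xi$ and $\xi'$ differ with probability at most $CNR^de^{-R}$, and $R\geq2\lambda t$. The three errors add up to $Ne^{-2\lambda t+o(t)}$ at most.
\end{proof}

Apply this on the torus of side $r=r(t):=\lceil4t^2\rceil$, at times $u\in[t,2t]$. There $\ell_r=o(t)$, and Proposition \ref{prosmall} gives $S_r^\alpha(u)\leq e^{-\lambda u+o(t)}$. Lemma \ref{poisson} thus yields $m^\alpha_r(u)=S_r^\alpha(u)+O(r^de^{-3\lambda u/2})$. Recall that $\lambda_r\to\lambda$, and set $\delta':=\min(\delta/2,\lambda/3)$. We obtain, uniformly in $\alpha$ and $u\in[t,2t]$,
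\begin{equation}\label{key}
m_r^\alpha(u)=e^{-\lambda_ru}\big(a_r(\alpha)+O(e^{-\delta't})\big).
\end{equation}

\begin{lem}\label{theta}
There exist $\kappa,\kappa_*>0$ such that, as $t\to\infty$,
\[
\theta_t(\mi)=\kappa e^{-\lambda t}\big(1+O(e^{-\delta't})\big),\qquad
\theta_t(*)=\kappa_*e^{-\lambda t}\big(1+O(e^{-\delta't})\big).
\]
\end{lem}
\begin{proof}
Let $\alpha\in\{\mi,*\}$ and $\varphi(t):=\ln\theta_t(\alpha)$. We have $m_r^\alpha(u)=r^d\theta_u(\alpha)$ and $a_r(\alpha)\geq c$. So by \eqref{key}, $\varphi(t)$ is finite for large $t$ and
\begin{equation}\label{aff}
\forall\, s\in[0,2],\qquad\varphi(t+s)-\varphi(t)=-\lambda_{r(t)}s+O(e^{-\delta't}).
\end{equation}
The increment $\varphi(t+2)-\varphi(t+1)$ can be computed from \eqref{aff} either at $t$ or at $t+1$. It follows that $\lambda_{r(t+1)}-\lambda_{r(t)}=O(e^{-\delta't})$, and by summation $\lambda_{r(t)}=\lambda+O(e^{-\delta't})$. Going back to \eqref{aff}, the oscillation of $u\mapsto\varphi(u)+\lambda u$ on $[t,t+1]$ is $O(e^{-\delta't})$. This function therefore converges to a finite limit, at the same rate.
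\end{proof}

We can now prove Theorems \ref{theo1} and \ref{theo3}. Put
\[
t_-:=\frac{3\ln(N)}{4\lambda},\qquad t_+:=\frac{2\ln(N)}{\lambda}.
\]
For $t\in[t_-,t_+]$ and large $n$, Lemma \ref{poisson} applies with an error at most $N^{-1/8}$. Lemma \ref{theta} gives $m_n^\mi(t)=\kappa Ne^{-\lambda t}(1+O(n^{-c}))$. Since $|e^{-a(1+\epsilon)}-e^{-a}|\leq C|\epsilon|$ for $a\geq0$ and $|\epsilon|\leq1/2$, we get on this interval
\[
1-S_n^\mi(t)=\exp(-\kappa Ne^{-\lambda t})+O(n^{-c}).
\]
The two functions compared here are non-decreasing, with values in $[0,1]$. They are within $O(n^{-c})$ of $0$ at $t_-$ and of $1$ at $t_+$. So the estimate extends to all $t\geq0$. Together with Lemma \ref{gap}, this is Theorem \ref{theo1}. The same argument with $\alpha=*$ gives Theorem \ref{theo3}.

\section{On the other initial configurations}\label{other}

For a general $y$, the time $\tau_n$ need not be sharp and the field $\xi$ is no longer stationary. An upper bound of the right order is still available:

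\begin{pro}\label{proall}
For large $n$, we have
\[
\forall\, y\in\Omega,\ \forall\, t\in[0,t_+],\qquad\PP_y[\tau_n>t]\leq CNe^{-\lambda t}.
\]
\end{pro}

The quantity to control is the largest density of leaders, $\Theta_n(t):=n^{-d}\max_{y}m_n^y(t)$.

\begin{lem}\label{Theta}
For all large $t$ and all $n\geq r(t)$, we have $\Theta_n(t)\leq Ce^{-\lambda t}$.
\end{lem}
\begin{proof}
Let $n\geq r\geq t^2$ and $R=\lceil c_0t\rceil$. The restriction of $y$ to a cube of side $r$ defines a configuration $y'$ on the torus of side $r$. For $v$ in the concentric cube of side $r-14R$, we have $\theta_t(y(v+\cdot))=\theta_t(y'(v+\cdot))$. The sum of these terms is thus at most $r^d\Theta_r(t)$. Averaging over the $N$ positions of the cube gives
\begin{equation}\label{mono}
\Theta_n(t)\leq(1-14R/r)^{-d}\,\Theta_r(t)\leq(1+C/t)\,\Theta_r(t).
\end{equation}

Set $\varrho(t):=\Theta_{r(t)}(t)/\theta_t(\mi)$. By \eqref{key}, with $r=r(t)$ and for both $u=t$ and $u=2t$,
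\[
\frac{\Theta_r(u)}{\theta_u(\mi)}=\frac{\max_ya_r(y)}{a_r(\mi)}\big(1+O(e^{-\delta't})\big).
\]
Combine this with \eqref{mono} at time $2t$, for the sides $r(2t)$ and $r(t)$. We get $\varrho(2t)\leq(1+C/t)\varrho(t)$ for all $t$ larger than some $t_0$. As $\Theta_r\leq1$, Lemma \ref{theta} shows that $\varrho$ is bounded on $[t_0,2t_0]$, provided $t_0$ is large. The product $\prod_k(1+C2^{-k}/t_0)$ converges, so $\varrho$ is bounded on $[t_0,\infty)$. We conclude with \eqref{mono} and Lemma \ref{theta}.
\end{proof}

Lemmas \ref{poisson} and \ref{Theta} give, for $t\leq t_+$ larger than a constant,
\[
\PP_y[\Psi_t(\pl)\neq y]=S_n^y(t)\leq m_n^y(t)+Ne^{-3\lambda t/2}\leq CNe^{-\lambda t}.
\]
For bounded $t$, the final bound is trivial. Reversing all the spins changes $h$ into $-h$ and preserves \eqref{range} and the spectral gaps, so the same bound holds for $\PP_y[\Psi_t(\mi)\neq y]$. One of these two events occurs when $\tau_n>t$, and Proposition \ref{proall} follows.

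Through \eqref{sst}, Proposition \ref{proall} gives the last inequality of Theorem \ref{theo2}. The first one comes from Theorem \ref{theo1}.

\medskip
There remains Corollary \ref{cor1}. By Theorems \ref{theo1} and \ref{theo3}, under $\PP_\mi$ as well as under $\PP$, the first two moments of $\tau_n\wedge t_+$ differ by $O(n^{-c}\ln^2(n))$ from those of the corresponding Gumbel law. The functions $t\mapsto\PP[\tau_n>t]$ and $t\mapsto\max_y\fs_y(t)$ are submultiplicative, and both are $O(n^{-c})$ at $t_+$. The second one dominates $\PP_\mi[\tau_n>t]$. So removing the truncation at $t_+$ changes these moments by $O(n^{-c}\ln^2(n))$ only. Finally, the law with distribution function $\exp(-\kappa Ne^{-\lambda t})$ has mean $(\ln(\kappa N)+\gamma)/\lambda$ and variance $\pi^2/(6\lambda^2)$, and similarly with $\kappa_*$. Since $\lambda_n\to\lambda$, the corollary is proved.

\begin{thebibliography}{99}

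\bibitem{ABF} M.~Aizenman, D.~J. Barsky and R.~Fern\'andez. The phase transition in a general class of Ising-type models is sharp. \emph{J. Stat. Phys.} 47, 1987.

\bibitem{ACM} M.~Arnaudon, K.~Coulibaly-Pasquier and L.~Miclo. On the separation cut-off phenomenon for Brownian motions on high dimensional spheres. arXiv:2207.06052, 2022.

\bibitem{AGG} R.~Arratia, L.~Goldstein and L.~Gordon. Two moments suffice for Poisson approximations: the Chen--Stein method. \emph{Ann. Probab.} 17, 1989.

\bibitem{CEGW} A.~Collevecchio, E.~M. El\c{c}i, T.~M. Garoni and M.~Weigel. On the coupling time of the heat-bath process for the Fortuin--Kasteleyn random-cluster model. \emph{J. Stat. Phys.} 170, 2018.

\bibitem{CP} K.~Coulibaly-Pasquier. Cutoff in separation profile for the flat torus, sphere, and projective spaces. arXiv:2603.22997, 2026.

\bibitem{DF} P.~Diaconis and J.~A. Fill. Strong stationary times via a new form of duality. \emph{Ann. Probab.} 18, 1990.

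\bibitem{DSC} P.~Diaconis and L.~Saloff-Coste. Separation cut-offs for birth and death chains. \emph{Ann. Appl. Probab.} 16, 2006.

\bibitem{DoF} W.~Doeblin and R.~Fortet. Sur des cha\^{\i}nes \`a liaisons compl\`etes. \emph{Bull. Soc. Math. France} 65, 1937.

\bibitem{DCT} H.~Duminil-Copin and V.~Tassion. A new proof of the sharpness of the phase transition for Bernoulli percolation and the Ising model. \emph{Comm. Math. Phys.} 343, 2016.

\bibitem{Fill} J.~A. Fill. An interruptible algorithm for perfect sampling via Markov chains. \emph{Ann. Appl. Probab.} 8, 1998.

\bibitem{FMMR} J.~A. Fill, M.~Machida, D.~J. Murdoch and J.~S. Rosenthal. Extension of Fill's perfect rejection sampling algorithm to general chains. \emph{Random Structures Algorithms} 17, 2000.

\bibitem{FN} P.~E. Francis and E.~Nestoridi. Limit profiles for separation distance. arXiv:2605.19084, 2026.

\bibitem{HLP} J.~Hermon, H.~Lacoin and Y.~Peres. Total variation and separation cutoffs are not equivalent and neither one implies the other. \emph{Electron. J. Probab.} 21, 2016.

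\bibitem{Hyn} T.~Hyndman. \emph{The coupling time for the Ising heat-bath dynamics and efficient optimization for statistical inference}. PhD thesis, University of Melbourne, 2019.

\bibitem{Lac} H.~Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44, 2016.

\bibitem{LY} A.~Lasota and J.~A. Yorke. On the existence of invariant measures for piecewise monotonic transformations. \emph{Trans. Amer. Math. Soc.} 186, 1973.

\bibitem{LS1} E.~Lubetzky and A.~Sly. Cutoff for the Ising model on the lattice. \emph{Invent. Math.} 191, 2013.

\bibitem{LS2} E.~Lubetzky and A.~Sly. Information percolation and cutoff for the stochastic Ising model. \emph{J. Amer. Math. Soc.} 29, 2016.

\bibitem{MO} F.~Martinelli and E.~Olivieri. Approach to equilibrium of Glauber dynamics in the one phase region. I. The attractive case. \emph{Comm. Math. Phys.} 161, 1994.

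\bibitem{Min} R.~A. Minlos. Invariant subspaces of the stochastic Ising high temperature dynamics. \emph{Markov Process. Related Fields} 2, 1996.

\bibitem{Ott} S.~Ott. Weak mixing and analyticity of the pressure in the Ising model. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{PS} F.~Pedrotti and J.~Salez. The local product condition implies cutoff. arXiv:2607.05345, 2026.

\bibitem{PW} J.~G. Propp and D.~B. Wilson. Exact sampling with coupled Markov chains and applications to statistical mechanics. \emph{Random Structures Algorithms} 9, 1996.

\bibitem{Sal} J.~Salez. Cutoff for non-negatively curved Markov chains. \emph{J. Eur. Math. Soc.} 26, 2024.

\bibitem{YS} S.~Yang and A.~Sly. Information percolation and cutoff for Potts Glauber dynamics. arXiv:2608.26259, 2026.

\end{thebibliography}

\end{document}
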